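# Maximum load and pointwise secrecy of linear hashing over an arbitrary finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the worst-case expected maximum load when $q^t$ keys are hashed to $\mathbb F_q^t$ by a uniformly random linear map. It is $\Theta(qt/\log(qt))$, with absolute constants, whenever $qt\le(3/2)^t$, and the upper bound holds for all $q$ and $t$. Thus linear hashing matches a fully random function up to a constant factor over every fixed finite field, which was known for $q=2$. The proof rests on a bound that, like Hayashi's, can be read in terms of the Rényi entropy of order $1+s$. The same bound yields a leftover hash lemma in the $\ell_\infty$ norm. For constant error, its entropy loss is optimal up to an additive constant over every finite field, which improves on the bound of Dhar and Dvir. We also obtain smooth lattice coverings of density $O(n^2)$.

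## I. Introduction

Universal hashing was introduced by Carter and Wegman [1]. Its basic example is a uniformly random linear map $h:\mathbb F_q^n\to\mathbb F_q^t$. For a set $S$ of keys, the *load* of $z\in\mathbb F_q^t$ is $L(z):=|S\cap h^{-1}(z)|$. We study
$$
\mathcal L(q,t):=\sup_n\ \max_{S\subset\mathbb F_q^n,\ |S|=q^t}\ \mathrm E_h\max_z L(z).
$$

Put $M:=q^t$. A fully random function has expected maximum load $\Theta(\log M/\log\log M)$, while universality alone guarantees only $O(\sqrt M)$. Alon, Dietzfelbinger, Miltersen, Petrank and Tardos [2] showed that the field matters. They proved the upper bound $O(\log M\log\log M)$ for $q=2$ and the lower bound $\Omega(M^{1/3})$ for $t=1$. Jaber, Kumar and Zuckerman [3] obtained the optimal order for $q=2$. Their argument is specific to the binary field. To our knowledge, the order of $\mathcal L(q,t)$ as $t\to\infty$ has remained open for every $q\ge3$. Our first aim is to determine it, together with its dependence on $q$.

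The same maps are used for privacy amplification. Bennett et al. [4] bounded the leaked information by the Rényi entropy of order 2, and Hayashi [5] improved their bound by using the order $1+s$. For recent work on averaged criteria of this kind, see [6]. Dhar and Dvir [7] considered a stronger requirement: *every* value of the hashed key must have probability $(1\pm\tau)/M$. They showed that linear hashing meets it when the mean load is polylogarithmic. A fully random function needs only a mean load of order $\tau^{-2}\log M$. Our second aim is to close this gap.

Our main estimate resembles that of [5] in the change of order. We estimate a Rényi quantity of order $1+s$ for small $s$, and convert it into a Shannon-type bound at the price of a factor of order $1/s$. Here the estimate cannot follow from universality alone, so we prove it by the method of multiplicities of Dvir, Kopparty, Saraf and Sudan [8]. We use the generic point of a subspace as Kopparty, Lev, Saraf and Sudan [9] did for Kakeya sets of higher rank. Kakeya maximal inequalities over finite fields are due to Ellenberg, Oberlin and Tao [10], and multiplicities that vary from point to point were used for them by Dhar [11]. The point here is to obtain a constant very close to 1 and to apply the inequality to nearly constant functions.

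Section II states this estimate, and Section III applies it to linear hashing. Section IV gives the matching converse and compares our bounds with earlier ones. Section V treats linear codes and lattices. The longer proofs are in the appendices. Logarithms are natural unless a base is shown, and $(x)_+:=\max\{x,0\}$.

## II. Uniformity of a point on a random flat

### A. Method based on Rényi entropy of order $1+s$

Let $1\le c\le N$, and let $V$ be a uniformly random $c$-dimensional subspace of $\mathbb F_q^N$. We write $\mathrm E_y$ for the uniform average over $\mathbb F_q^N$. For a real function $w$ on $\mathbb F_q^N$, define
$$
w^*(V):=\max_{x}\ q^{-c}\sum_{y\in x+V}w(y),\qquad
\|w\|_p:=(\mathrm E_y|w(y)|^p)^{1/p},\qquad
\kappa:=\frac{q-1}{q^c}.
$$
The following theorem is proved in Appendix I.

**Theorem 1.** *Every function $w\ge0$ satisfies*
$$
\mathrm E_V\bigl(w^*(V)-\|w\|_N\bigr)_+\le\kappa\|w\|_N. \tag{1}
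$$

To interpret (1), let an adversary see $V$ and choose a shift $x(V)$, and let $Y$ be uniform on $x(V)+V$. Put $p:=q^NP^Y$. The Rényi divergence of $Y$ from the uniform distribution is
$$
D_{1+s}(Y):=N\log q-H_{1+s}(Y)=\frac{1+s}{s}\log\|p\|_{1+s}.
$$
Let $N\ge2$ and $s=1/(N-1)$, so that $1+s$ and $N$ are conjugate exponents. By (1), $\mathrm E_y\,p(y)w(y)\le(1+\kappa)\|w\|_N$ for all $w\ge0$. Duality gives $\|p\|_{1+s}\le1+\kappa$, and hence
$$
N\log q-H(Y)\le D_{1+s}(Y)\le\frac{1+s}{s}\,\kappa=N\kappa. \tag{2}
$$

We will use this bound in its dual form. For a real function $g$, put $w:=e^{g/N}$ and $\psi:=\log\mathrm E_ye^{g(y)}$. Then $\|w\|_N=e^{\psi/N}$, and Jensen's inequality gives $w^*\ge e^{g^*/N}$. Therefore
$$
\frac{g^*-\psi}{N}\le\log\frac{w^*}{\|w\|_N}\le\frac{w^*}{\|w\|_N}-1,
$$
and (1) yields
$$
\mathrm E_V\bigl(g^*(V)-\log\mathrm E_ye^{g(y)}\bigr)_+\le N\kappa. \tag{3}
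$$

Now let $f:\mathbb F_q^N\to[0,1]$. The load of a coset of $V$ is the sum of $f$ over it. Denote the largest and smallest loads by $L_{\max}$ and $L_{\min}$, and the mean load by $\mu:=q^c\,\mathrm E_yf(y)$. For $\lambda>0$, convexity and $\log(1+x)\le x$ give
$$
\log\mathrm E_ye^{\pm\lambda f(y)}\le(e^{\pm\lambda}-1)\,\mathrm E_yf(y).
$$
We substitute $g=\pm\lambda f$ in (3) and multiply by $q^c/\lambda$. With $K:=(q-1)N$, we obtain
$$
\mathrm E_V\Bigl(L_{\max}-\mu\frac{e^\lambda-1}{\lambda}\Bigr)_+\le\frac K\lambda,\qquad
\mathrm E_V\Bigl(\mu\frac{1-e^{-\lambda}}{\lambda}-L_{\min}\Bigr)_+\le\frac K\lambda. \tag{4}
$$

For $0<\tau\le1$, choose $\lambda=\tau/2$. Then $(e^\lambda-1)/\lambda\le1+\tau/2$ and $(1-e^{-\lambda})/\lambda\ge1-\tau/2$. For $\mu>0$, Markov's inequality gives
$$
\mathrm P_V\{\text{some load differs from }\mu\text{ by more than }\tau\mu\}\le\frac{8K}{\tau^2\mu}. \tag{5}
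$$

### B. Method based on Rényi entropy of order 2

No fixed order greater than 1 can replace $1+s$ in (2). If the adversary always chooses $x(V)=0$, then $P^Y(0)=q^{-c}$, and so
$$
D_{1+s}(Y)\ge\Bigl(N-c-\frac cs\Bigr)\log q.
$$
Fix $q$ and take $c=\lceil2\log_qN\rceil$. For every fixed $s>0$, and in particular for order 2, this lower bound grows linearly in $N$. The right side of (2) tends to zero for the same parameters.

## III. Linear hashing in a general framework

Let $t\ge1$, and let $h$ be uniform among all linear maps $\mathbb F_q^n\to\mathbb F_q^t$. To treat sets and distributions together, we allow weighted keys.

**Condition 1.** The function $f:\mathbb F_q^n\to[0,1]$ satisfies $\sum_xf(x)=\mu q^t$, where $\mu>0$.

The load of $z$ is now $L(z):=\sum_{x:h(x)=z}f(x)$. Appendix II removes the dependence on the input dimension from (4), with the following result.

**Theorem 2.** *Assume Condition 1, and put*
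$$
N:=2t+\lceil2(\log_q\mu)_+\rceil,\qquad K:=(q-1)N.
$$
*Then, for every $\lambda>0$,*
$$
\mathrm E_h\Bigl(L_{\max}-\mu\frac{e^\lambda-1}{\lambda}\Bigr)_+\le\frac K\lambda+\frac12,\qquad
\mathrm E_h\Bigl(\mu\frac{1-e^{-\lambda}}{\lambda}-L_{\min}\Bigr)_+\le\frac K\lambda+\frac12. \tag{6}
$$

The choice $\lambda=\log(1+K/\mu)$ gives
$$
\mathrm E_hL_{\max}\le\frac{2K}{\log(1+K/\mu)}+\frac12. \tag{7}
$$
For $0<\tau\le1$, the choice $\lambda=\tau/2$ gives, as in (5),
$$
\mathrm P_h\Bigl\{\max_z|L(z)-\mu|>\tau\mu\Bigr\}\le2\cdot\frac{2K/\tau+1/2}{\tau\mu/2}\le\frac{10K}{\tau^2\mu}. \tag{8}
$$

We apply (8) to key generation from a random variable $X$ on $\mathbb F_q^n$, independent of $h$. Its min-entropy is $H_{\min}(X):=-\log\max_xP^X(x)$.

**Theorem 3.** *Let $0<\tau,\delta\le1$ and $T:=t+\log_q\frac1{\tau\delta}$. Assume that*
$$
H_{\min}(X)\ge t\log q+\log\frac{256\,qT}{\tau^2\delta}. \tag{9}
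$$
*Then, with probability at least $1-\delta$ over $h$,*
$$
\bigl|P^{h(X)}(z)-q^{-t}\bigr|\le\tau q^{-t}\qquad\text{for all }z\in\mathbb F_q^t. \tag{10}
$$

*Proof.* Put $\mu:=256qT/(\tau^2\delta)$ and $f:=\mu q^tP^X$. By (9), Condition 1 holds. Since $\log_q\mu\le9+T+2(T-t)$, we have
$$
N\le2t+1+2\log_q\mu\le6T+17\le23T.
$$
Hence the right side of (8) is at most $230\,\delta/256$. ∎

When an eavesdropper holds a classical variable $E$, the theorem applies to each conditional distribution $P^{X|E=e}$ satisfying (9). The exceptional set of maps may depend on $e$.

## IV. Converse and comparison with existing bounds

The factor $q-1$ in $K$ is necessary. Appendix III shows this by combining many copies of the quadratic Kakeya sets of [12], [13].

**Lemma 1.** *Let $b,r$ be positive integers with $br\le t$. There exist $n>t$ and $S\subset\mathbb F_q^n$ such that*
$$
(q-1)r\,2^{-b}\le\frac{|S|}{q^t}\le(q-1)r\Bigl(\frac23\Bigr)^b,\qquad
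\mathrm P_h\{L_{\max}\ge(q-1)r\}>\frac14.
$$

**Theorem 4.** *For every prime power $q$ and every $t\ge1$,*
$$
\mathcal L(q,t)\le\frac{5\,qt}{\log(qt)}.
$$
*If $qt\le(3/2)^t$, then also*
$$
\mathcal L(q,t)\ge\frac{qt}{64\log(qt)}.
$$

*Proof.* For the upper bound, use (7) with $f=1_S$, $\mu=1$ and $K=2(q-1)t$. Since $1+K\ge qt$, the bound is at most $4qt/\log(qt)+1/2\le5qt/\log(qt)$.

For the lower bound, take $b:=\lceil\log_{3/2}(qt)\rceil$ and $r:=\lfloor t/b\rfloor$. The assumption gives $b\le t$, so $r\ge t/(2b)$. Also $b\le4\log(qt)$. The set in Lemma 1 has at most $q^t$ elements, and we add keys until it has exactly $q^t$. Its expected maximum load is at least $(q-1)r/4\ge qt/(64\log(qt))$. ∎

For fixed $q$, Theorem 4 gives $\mathcal L(q,t)=\Theta(\log M/\log\log M)$. The case $q=2$ is the theorem of [3]. Its proof uses the independence of the two points $x,x+v$ of a random line, whereas for $q\ge3$ the points of a line are only pairwise independent. If $q\to\infty$ with $qt\le(3/2)^t$, the ratio of $\mathcal L(q,t)$ to $\log M/\log\log M$ tends to infinity. In this range, therefore, linear hashing has the optimal order exactly when the field size is bounded.

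Next, we consider the entropy loss $H_{\min}(X)-t\log q$. For constant $\tau$ and $\delta$, Theorem 3 requires the loss $\log(qt)+O(1)$. Conversely, take $b=1$ and $r=t$ in Lemma 1, and let $X$ be uniform on $S$. The loss is then at least $\log(qt/4)$. Nevertheless, with probability greater than $1/4$, some value has probability at least $\frac32q^{-t}$. So, for fixed $\tau<1/2$ and $\delta\le1/4$, the optimal loss is
$$
\log(qt)+O(1),
$$
uniformly in $q$ and $t$.

The second moment method gives (8) with $M=q^t$ in place of $10K$. Dhar and Dvir [7] reduced the required mean load to a polynomial in $\log|S|$, $1/\tau$ and $1/\delta$ for the binary field, and they also treated large fields. Their power of $\log|S|$ is greater than one. For fixed $q$ and $\delta$, and for $\tau\ge1/M$, Theorem 3 requires only the mean load $O(\tau^{-2}\log M)$. This is the order needed by a fully random function.

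## V. Linear codes and lattices

Let $V\subset\mathbb F_q^n$ be a uniformly random linear code of dimension $c\ge1$. Let $\mathcal E$ be any set of error patterns with $|\mathcal E|q^{c-n}\le q^{-\epsilon n}$, where $\epsilon>0$. Applying (4) with $f=1_{\mathcal E}$ and $\lambda=\epsilon n\log q$, we obtain
$$
\mathrm E_V\max_x|\mathcal E\cap(x+V)|\le\frac{1+(q-1)n}{\epsilon n\log q}\le\frac{q}{\epsilon\log q}.
$$
Thus the expected list size is $O_q(1/\epsilon)$, whatever the shape of $\mathcal E$. For Hamming balls, Guruswami, Håstad and Kopparty [14] proved the order $1/\epsilon$ with high probability, with a constant that also depends on the radius.

Ordentlich, Regev and Weiss [15] used [7] to construct lattices that cover $\mathbb R^n$ almost evenly by translates of a given convex body, with density $n^{3+\sigma}$ for any fixed $\sigma>0$. Appendix IV follows their discretization, with (5) in place of [7], and lowers the exponent to 2.

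**Theorem 5.** *There is an absolute constant $C$ with the following property. For $0<\tau<1$, $n\ge n_0(\tau)$ and every convex body $B\subset\mathbb R^n$, there is a lattice $\Lambda'$ whose density $\mu_0:=\operatorname{vol}B/\operatorname{covol}\Lambda'$ is at most $Cn^2/\tau^3$, and which satisfies*
$$
(1-\tau)\mu_0\le|\Lambda'\cap(B+x)|\le(1+\tau)\mu_0\qquad\text{for all }x\in\mathbb R^n.
$$

## VI. Discussion

A single estimate of Rényi order $1+1/(N-1)$ determines both the order of the maximum load of linear hashing and its entropy loss under the pointwise criterion. In both problems, the quantity $\log M=t\log q$ that governs a fully random function is replaced by $qt$.

We have not determined the leading constant in Theorem 4, the order of $\mathcal L(q,t)$ for $qt>(3/2)^t$, or the best dependence on $\delta$ in Theorem 3. Our proof needs a uniformly random kernel, so it does not cover the Toeplitz matrices used in [5].

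## Appendix I. Proof of Theorem 1

The Hasse derivatives of a polynomial $Q$ are defined by $Q(x+z)=\sum_iQ^{(i)}(x)z^i$, where $i$ runs over multi-indices. The multiplicity $\operatorname{mult}(Q,x)$ is the least $|i|$ with $Q^{(i)}(x)\ne0$. We use three facts from [8], which hold over every field.

- (a) $\operatorname{mult}(Q^{(i)},x)\ge\operatorname{mult}(Q,x)-|i|$.
- (b) $\operatorname{mult}(Q\circ\phi,a)\ge\operatorname{mult}(Q,\phi(a))$ for every polynomial map $\phi$.
- (c) If $Q\ne0$ has $k$ variables and $A$ is a nonempty finite subset of the field, then the average of $\operatorname{mult}(Q,a)$ over $a\in A^k$ is at most $\deg Q/|A|$.

**Generating $V$.** Choose independent uniform vectors $v_1,\dots,v_c\in\mathbb F_q^N$. Then choose $V$ uniformly among the $c$-dimensional subspaces containing them. By invariance under $GL_N(\mathbb F_q)$, the subspace $V$ is uniform. Every coset of $V$ is a disjoint union of cosets of the span of the $v_j$, so
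$$
w^*(V)\le\max_x\ q^{-c}\sum_{a\in\mathbb F_q^c}w\Bigl(x+\sum_ja_jv_j\Bigr). \tag{11}
$$

**Interpolation.** For a positive integer $J$, put
$$
m(y):=\lceil Jw(y)\rceil,\qquad d:=\Bigl\lceil\Bigl(\sum_y(m(y)+N)^N\Bigr)^{1/N}\Bigr\rceil.
$$
Then $d/J\to q\|w\|_N$ as $J\to\infty$. Moreover,
$$
\binom{d+N}{N}>\frac{d^N}{N!}\ge\sum_y\binom{m(y)+N-1}{N}.
$$
The left side counts the monomials of degree at most $d$. The right side counts the homogeneous linear conditions expressing $\operatorname{mult}(Q,y)\ge m(y)$ for all $y\in\mathbb F_q^N$. Hence some nonzero polynomial $Q$ over $\mathbb F_q$, of degree $d_0\le d$, satisfies all of them. Let $Q_0$ be its homogeneous part of degree $d_0$. These polynomials do not depend on the $v_j$.

**Averaging over directions.** Let $T_1,\dots,T_c$ be indeterminates, and put
$$
A:=\Bigl\{\sum_ja_jT_j:a\in\mathbb F_q^c\Bigr\}\subset\mathbb F_q(T_1,\dots,T_c).
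$$
Then $|A|=q^c$, and the point $\xi:=\sum_jT_jv_j$ is uniform on $A^N$. By (c), the multiplicity $\ell:=\operatorname{mult}(Q_0,\xi)$ satisfies
$$
\mathrm E\,\ell\le d/q^c. \tag{12}
$$

**Restriction to a flat.** Fix $v_1,\dots,v_c$, and choose $i$ with $|i|=\ell$ and $Q_0^{(i)}(\xi)\ne0$. For any $x\in\mathbb F_q^N$, consider
$$
R_x(T_1,\dots,T_c):=Q^{(i)}\Bigl(x+\sum_jT_jv_j\Bigr).
$$
Its degree is at most $d_0-\ell$, and its homogeneous part of that degree is $Q_0^{(i)}(\xi)$. So $R_x\ne0$ for every $x$. By (a) and (b),
$$
\operatorname{mult}(R_x,a)\ge m\Bigl(x+\sum_ja_jv_j\Bigr)-\ell\qquad(a\in\mathbb F_q^c).
$$
Applying (c) to $R_x$ on $\mathbb F_q^c$, we obtain
$$
q^{-c}\sum_am\Bigl(x+\sum_ja_jv_j\Bigr)\le\ell+\frac{d-\ell}{q}=\frac dq+\frac{q-1}{q}\,\ell.
$$

The right side does not depend on $x$. Since $Jw\le m$, (11) and (12) give
$$
\mathrm E_V\Bigl(w^*(V)-\frac d{qJ}\Bigr)_+\le\frac{q-1}{q^c}\cdot\frac d{qJ}.
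$$
Letting $J\to\infty$ proves (1). ∎

## Appendix II. Proof of Theorem 2

Let $h_1:\mathbb F_q^n\to\mathbb F_q^N$ be a uniform linear map. Independently, let $h_2:\mathbb F_q^N\to\mathbb F_q^t$ be a uniform surjective linear map. For each $h_2$, the composition $h_2h_1$ is uniform, so we may take $h=h_2h_1$. The kernel of $h_2$ is a uniform subspace of dimension $N-t\ge1$.

Define
$$
f_1(y):=\sum_{x:h_1(x)=y}f(x),\qquad f':=\min\{f_1,1\},\qquad\Delta:=\sum_y\bigl(f_1(y)-f'(y)\bigr).
$$
Numbers $a_j\in[0,1]$ satisfy $(\sum_ja_j-1)_+\le\sum_{j<k}a_ja_k$. This follows from Bonferroni's inequality for independent events with probabilities $a_j$. Two distinct keys collide under $h_1$ with probability $q^{-N}$. Therefore
$$
\mathrm E\,\Delta\le\frac{(\mu q^t)^2}{2q^N}\le\frac12.
$$

Let $L'(z)$ be the loads of $f'$ under $h_2$, and let $\mu'$ be their mean. Then
$$
L'(z)\le L(z)\le L'(z)+\Delta,\qquad\mu-\Delta\le\mu'\le\mu.
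$$
Since $(1-e^{-\lambda})/\lambda\le1$, each positive part in (6) exceeds the corresponding positive part for $L'$ and $\mu'$ by at most $\Delta$. Applying (4) to $f'$ for fixed $h_1$, and then averaging over $h_1$, proves (6). ∎

## Appendix III. Proof of Lemma 1

For $a\in\mathbb F_q\setminus\{0\}$, put $U_a:=\{\gamma^2+a\gamma:\gamma\in\mathbb F_q\}$. For odd $q$, this is a translate of the set of squares, so $|U_a|=(q+1)/2$. For even $q$, the map $\gamma\mapsto\gamma^2+a\gamma$ is additive with kernel $\{0,a\}$, so $|U_a|=q/2$. In both cases $1/2\le|U_a|/q\le2/3$.

Choose $c\ge2$ with $q^{c-1}\ge r$. Choose distinct $u_1,\dots,u_r\in\mathbb F_q^{c-1}$ and disjoint sets $I_1,\dots,I_r\subset\{1,\dots,t\}$ of size $b$. With $n:=c+t$, define
$$
S:=\bigcup_{j=1}^r\bigl\{(a,u_j,y)\in\mathbb F_q\times\mathbb F_q^{c-1}\times\mathbb F_q^t:\ a\ne0,\ y_i\in U_a\text{ for all }i\in I_j\bigr\}.
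$$
The bounds on $|S|$ follow from those on $|U_a|$.

The restriction of $h$ to the last $t$ coordinates is invertible with probability $\prod_{i=1}^t(1-q^{-i})>1/4$. In that case, there are a vector $v$ and a matrix $W$ such that the fibers of $h$ are the sets
$$
\{(a,u,\ x+av+Wu):a\in\mathbb F_q,\ u\in\mathbb F_q^{c-1}\},\qquad x\in\mathbb F_q^t.
$$
Because the $I_j$ are disjoint, we can choose $x$ with $x_i=v_i^2-(Wu_j)_i$ for all $j$ and all $i\in I_j$. In this fiber, the point with first coordinates $(a,u_j)$ has $y_i=v_i^2+av_i$ for $i\in I_j$. It lies in $S$ whenever $a\ne0$. So the fiber contains $(q-1)r$ keys. ∎

## Appendix IV. Proof of Theorem 5

We use the following consequence of Butler's theorem [16] and the Rogers–Shephard inequality [17]. There is an absolute constant $\rho\ge1$ such that, for every convex body $B'$, some lattice gives both a packing by $B'$ and a covering by $\rho B'$.

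We may assume that $0$ is interior to $B$. Put $\eta:=\tau/(20n)$, choose a prime $q\in[6\rho/\eta,12\rho/\eta]$, and put
$$
\mu_0:=300\,qn/\tau^2=O(n^2/\tau^3).
$$

**The initial lattice.** Take the lattice above for $B'=3B$. Dilating it by a suitable factor in $[1,q^{1/n})$, we obtain a lattice $\Lambda$ and an integer $c\ge1$ with
$$
q^c\operatorname{vol}B/\operatorname{covol}\Lambda=\mu_0.
$$
For large $n$ we have $q^{1/n}\le2$. Hence $\Lambda+6\rho B=\mathbb R^n$, while $2B$ injects into $\mathbb R^n/\Lambda$. Also $q^c\le\mu_0(6\rho)^n<q^n$ for large $n$, so $c<n$.

**Discretization.** The lattice $\Gamma:=\Lambda/q$ satisfies $\Gamma+\eta B=\mathbb R^n$. So it has a measurable fundamental domain $F\subset\eta B$, and $-F$ is also a fundamental domain. Put $B_\pm:=(1\pm\eta)B$. Convexity gives
$$
(\Gamma\cap B_+)+F\subset(1+2\eta)B,\qquad(1-2\eta)B\subset(\Gamma\cap B_-)-F.
$$
The sets $\Gamma\cap B_\pm$ inject into $\Gamma/\Lambda\cong\mathbb F_q^n$. Call their images $S_\pm$, and put $\mu_\pm:=|S_\pm|q^{c-n}$. Comparing volumes, we obtain
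$$
(1-\tau/10)\mu_0\le\mu_-\le\mu_+\le e^{\tau/10}\mu_0.
$$

**The final lattice.** Apply (5) to $1_{S_+}$ and $1_{S_-}$, with $N=n$ and tolerance $\tau/4$. Each failure probability is at most $128qn/(0.9\,\tau^2\mu_0)<1/2$. So some subspace $V$ of dimension $c$ succeeds for both sets. Its preimage $\Lambda'\subset\Gamma$ is a lattice with $\operatorname{vol}B/\operatorname{covol}\Lambda'=\mu_0$. For every $y\in\Gamma$,
$$
|\Lambda'\cap(B_++y)|\le(1+\tau/4)\mu_+,\qquad|\Lambda'\cap(B_-+y)|\ge(1-\tau/4)\mu_-.
$$

Given $x\in\mathbb R^n$, choose $y,y'\in\Gamma$ with $x\in y+\eta B$ and $y'\in x+\eta B$. Then
$$
B_-+y'\subset B+x\subset B_++y.
$$
The theorem follows because $(1+\tau/4)e^{\tau/10}\le1+\tau$ and $(1-\tau/4)(1-\tau/10)\ge1-\tau$. ∎
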